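\documentclass[11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\Sch}{\Sigma_{\mathrm{ch}}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\Pin}{\operatorname{Pin}}
\newcommand{\s}{\mathfrak s}
\newcommand{\p}{\mathfrak p}
\newcommand{\tom}{\tilde\omega}

\begin{document}
\title{The classification of surfaces with simply-connected complements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify compact locally flat surfaces with simply-connected complement in a compact simply-connected 4-manifold, up to topological isotopy rel.\ boundary. The boundary of the 4-manifold is arbitrary, and the surface may be disconnected or nonorientable. A connected surface is determined by its topological type, homology class and normal Euler number. In general two more invariants are needed: a mod 2 linking number for each pair of nonorientable components, and a $\Pin^-$ structure on the characteristic part. We also determine the values that the invariants take.
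\end{abstract}
\maketitle

\section{Introduction}

Boyer \cite{Boy93} showed that a closed connected oriented surface with simply-connected complement in a closed 4-manifold is determined up to isotopy by its genus and homology class. Pyronneau \cite{Pyr} recently reached the same conclusion rel.\ boundary when the 4-manifold has boundary $S^3$ and the surface is bounded by a knot. In this article we remove all the hypotheses on the boundary and on the type of the surface.

Let $X$ be a compact oriented simply-connected 4-manifold, whose boundary may be empty or disconnected. Let $\Sigma=\Sigma_1\sqcup\dots\sqcup\Sigma_m$ be a nonempty compact surface, and let $\cN$ be the set of $k$ for which $\Sigma_k$ is nonorientable. We compare homotopic embeddings $f_0,f_1\colon\Sigma\to X$ with simply-connected complements using three invariants.
\begin{itemize}
\item The normal Euler number $e_k(f_i)$ of $\Sigma_k$, relative to a fixed framing of its boundary.
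\item For distinct $j,k\in\cN$, the number $\lk_{jk}(f_0,f_1)\in\Z_2$ of times that a curve $\gamma_k\subset\Sigma_k$ dual to $w_1$ passes through $\Sigma_j$ during a homotopy (Definition~\ref{def:lk}).
\item At most one union of components is characteristic. Call it $\Sch=\bigsqcup_{j\in\cC}\Sigma_j$, and put $\Sch=\emptyset$ if there is none. An embedding $f$ induces a $\Pin^-$ structure on $\Sch$, with Guillou--Marin form $q_f\colon H_1(\Sch;\Z_2)\to\Z_4$. The two structures differ by a class
\[
\omega(f_0,f_1)\in\Omega:=\operatorname{coker}\bigl(H^0(\partial X;\Z_2)\to H^1(\Sch,\partial\Sch;\Z_2)\bigr)
\]
(Definition~\ref{def:omega}). If $\partial\Sigma$ is empty or connected, it vanishes exactly when $q_{f_0}=q_{f_1}$.
\end{itemize}

\begin{theorem}\label{main}
Let $f_0,f_1\colon\Sigma\to X$ be embeddings that agree on $\partial\Sigma$ and have simply-connected complements. They are topologically ambiently isotopic rel.\ boundary if and only if
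\begin{enumerate}
\item[(i)] $f_0$ and $f_1$ are homotopic rel.\ boundary,
\item[(ii)] $e_k(f_0)=e_k(f_1)$ for all $k\in\cN$,
\item[(iii)] $\lk_{jk}(f_0,f_1)=0$ for all distinct $j,k\in\cN$, and
\item[(iv)] $\omega(f_0,f_1)=0$.
\end{enumerate}
\end{theorem}

Theorem~\ref{unparam} is the corresponding statement for unparametrized surfaces. When the surface is connected, the last two conditions disappear from it.

\begin{corollary}\label{connected}
Let $F_0,F_1\subset X$ be homeomorphic compact connected surfaces with the same boundary and with simply-connected complements.
\begin{enumerate}
\item[(a)] If they are oriented, with the same oriented boundary, then they are isotopic rel.\ boundary as oriented surfaces if and only if $[F_0\cup-F_1]=0$ in $H_2(X;\Z)$.
\item[(b)] If they are nonorientable, then they are isotopic rel.\ boundary if and only if $[F_0\cup F_1]=0$ in $H_2(X;\Z_2)$ and $e(F_0)=e(F_1)$.
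\end{enumerate}
\end{corollary}

The case of (a) in which $\partial X=S^3$ and $\partial F_i$ is a knot is \cite[Theorem 1.1]{Pyr}.

Whether a homotopy class contains an embedding with simply-connected complement is decided by Kasprowski, Powell, Ray and Teichner \cite[Section 1]{KPRT}. The next theorem lists all the isotopy classes in such a homotopy class. In it, cohomology classes are regarded as elements of $H_1(\Sch;\Z_2)$ by duality.

\begin{theorem}\label{realize}
Let $f_0\colon\Sigma\to X$ have simply-connected complement, and let $n=|\cN|$. Sending $f$ to
\[
a_k=\tfrac14\bigl(e_k(f)-e_k(f_0)\bigr),\qquad l_{jk}=l_{kj}=\lk_{jk}(f_0,f),\qquad \omega=\omega(f_0,f)
\]
gives a bijection from the isotopy classes of embeddings that are homotopic to $f_0$ and have simply-connected complement, to the triples $(a,l,\omega)\in\Z^n\times\Z_2^{n(n-1)/2}\times\Omega$ satisfying
\begin{align}
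\omega(\gamma_k)&\equiv a_k+\textstyle\sum_{j\in(\cC\cap\cN)\setminus\{k\}}l_{jk}\pmod 2\quad\text{for all }k\in\cC\cap\cN,\tag{R1}\\
q_{f_0}(\omega)&\equiv-\textstyle\sum_{k\in\cC\cap\cN}a_k\pmod 4.\tag{R2}
\end{align}
Both conditions are vacuous if $\Sch=\emptyset$.
\end{theorem}

It follows that Corollary~\ref{connected} fails for disconnected surfaces, in two ways. In $\#^3\CP^2$, take lines in the first two summands and add an unknotted projective plane to each by connected sum. There are exactly two isotopy classes with this homotopy class, these Euler numbers and simply-connected complement, and $\lk_{12}$ distinguishes them. In $\#^2\CP^2$, add an unknotted torus to each of the two lines, and choose $\omega$ so that $q_{f_0}$ takes the value $2$ on both of its components. This gives a homotopic pair of tori that, by Theorem~\ref{unparam}, is not isotopic to the first under any reparametrization.

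We also determine which mapping classes extend, generalizing and sharpening \cite[Theorem 4.3]{Pyr}. Let $\mathcal M(\Sigma)$ be the group of homeomorphisms of $\Sigma$ that fix $\partial\Sigma$ pointwise, preserve each component, and preserve the orientation of each orientable component.

\begin{corollary}\label{flexible}
Let $f\colon\Sigma\to X$ have simply-connected complement and let $\phi\in\mathcal M(\Sigma)$. Then $\phi$ extends to an orientation-preserving homeomorphism of $X$ fixing $\partial X$ if and only if $\omega(f,f\phi)=0$. In that case the extension can be chosen isotopic to the identity rel.\ boundary.
\end{corollary}

The proof of Theorem~\ref{main} has three steps.
\begin{enumerate}
\item We identify the two tubular neighborhoods and glue the exteriors into a closed 4-manifold $Z$, which bounds an explicit 5-manifold $V$. Conditions (iii) and (iv) let us choose the identification so as to control the torsion of $H_2(V)$ and the parity of $Z$.
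\item Using $V$, we select a Lagrangian in $H_2(Z)$. It determines an $h$-cobordism between the exteriors, and so a homeomorphism $\Phi$ of $X$ with $\Phi f_0=f_1$.
\item For general $\partial X$, a homeomorphism acting trivially on $H_2(X)$ need not be isotopic to the identity. Our Lagrangian makes the finer \emph{variation} of $\Phi$ vanish, and a theorem of Orson and Powell \cite{OP} completes the proof.
\end{enumerate}

\subsection*{Previous uniqueness results}
The scheme of extending a map of tubular neighborhoods over the exteriors and then using the mapping class group of $X$ is due to Boyer \cite{Boy93}, and is followed in \cite{Pyr}. Building $h$-cobordisms from Lagrangians goes back to Wall \cite{Wal}, and Proposition~\ref{extend} is a variant of Boyer's extension theorem \cite{Boy86}. Quadratic forms are used to obtain spin unions of exteriors in \cite{Boy93,COP,Pyr}. The invariant $\lk_{jk}$ is a relative form of the mod 2 linking of nonorientable surfaces in $S^4$; compare \cite{CKSS}.

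Sunukjian \cite{Sun} approached the closed oriented case through concordance. Hellsten \cite[Theorem A]{Hel} proved that the conditions of Corollary~\ref{connected} classify connected surfaces up to concordance, with no hypothesis on the complement. Thus concordant connected surfaces with simply-connected complements are isotopic. Without a hypothesis on the complement, homotopic links of spheres need not be concordant \cite{MS}. Uniqueness for connected orientable surfaces with finite cyclic knot group, which we do not treat, is studied by Lee and Wilczy\'nski \cite{LW} for closed $X$ and by Pencovitch \cite{Pen} for $\partial X=S^3$. For extendable mapping classes and the Rokhlin obstruction, see \cite{Hir,LL}.

\subsection*{Organization}
Section~\ref{sec:alg} defines $\lk_{jk}$ and studies $Z$ and $V$. Section~\ref{sec:spin} defines $\omega$ and arranges that $Z$ is spin when the exteriors are. Section~\ref{sec:proof} proves Theorem~\ref{main} and its corollaries, and Section~\ref{sec:real} proves Theorem~\ref{realize}.

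\subsection*{Conventions}
Manifolds are topological, and coefficients are integral unless indicated. The orientable components of $\Sigma$ are oriented. Embeddings of $\Sigma$ are proper and locally flat, and have simply-connected complement. They all agree on $\partial\Sigma$, whose image is a link $K$ with a fixed framed tubular neighborhood $\nu K$. Normal bundles extending $\nu K$ exist and are unique up to ambient isotopy \cite[Section 9.3]{FQ}. Homotopies and isotopies are rel.\ boundary, and isotopies are ambient. Intersection numbers of chains are defined by duality. A \emph{Lagrangian} of a unimodular form is a subgroup $L$ with $L=L^\perp$.

\section{The algebraic topology of a pair of exteriors}\label{sec:alg}

\subsection{Homotopy classes and exteriors}
Put $\Lambda_j=\Z_2$ for $j\in\cN$ and $\Lambda_j=\Z$ otherwise. The group $H_2(X)\cong\pi_2(X)$ is free. The only obstruction to a homotopy from $f_0$ to $f_1$ lies in $H^2(\Sigma,\partial\Sigma;\pi_2X)$, so
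\begin{equation}\label{eq:htpy}
f_0\simeq f_1\iff[f_0(\Sigma_j)\cup-f_1(\Sigma_j)]=0\in H_2(X;\Lambda_j)\text{ for all }j.
\end{equation}
For orientable $\Sigma_j$, the Euler number $e_j$ is an intersection number of relative cycles, and hence a homotopy invariant.

Let $E$ be the exterior of an embedding $f$. The Thom isomorphism identifies $H_2(X,E)$ with $\Lambda:=\bigoplus_j\Lambda_j$ and gives an exact sequence
\begin{equation}\label{eq:lambda}
H_2(E)\to H_2(X)\xrightarrow{\ \lambda\ }\Lambda\to0,\qquad\lambda_j(x)=x\cdot f(\Sigma_j).
\end{equation}
A union of components is \emph{characteristic} if its intersection number with each $x\in H_2(X)$ is $x\cdot x$ mod 2. The empty union is characteristic exactly when $X$ is spin.

\begin{lemma}\label{char}
At most one union of components is characteristic, and $E$ is spin if and only if there is one.
\end{lemma}
\begin{proof}
Since $E$ is simply-connected, it is spin if and only if its form is even. By \eqref{eq:lambda}, this means that $x\mapsto x\cdot x$ mod 2 factors through $\lambda$. Such a factorization is unique, and homomorphisms $\Lambda\to\Z_2$ correspond to unions of components.
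\end{proof}

\subsection{The linking invariant}
For $k\in\cN$, fix an oriented simple closed curve $\gamma_k$ in the interior of $\Sigma_k$ with orientable complement. A closed curve in $\Sigma_k$ meets $\gamma_k$ an odd number of times exactly when it is one-sided. The classes $[\gamma_k]$ form a basis of the torsion subgroup $\Z_2^{\cN}$ of $H_1(\Sigma,\partial\Sigma)$.

Given a homotopy $f_t$, we may assume that it keeps the interior of $\Sigma$ in the interior of $X$. Its \emph{track} is the map $T\colon\Sigma\times I\to X\times I$ given by $T(x,t)=(f_t(x),t)$.

\begin{definition}\label{def:lk}
For homotopic embeddings $f_0,f_1$ and distinct $j,k\in\cN$, set
\[
\lk_{jk}(f_0,f_1):=T(\Sigma_j\times I)\cdot T(\gamma_k\times I)\in\Z_2.
\]
\end{definition}

\begin{lemma}\label{lk}
This number is independent of the homotopy and of $\gamma_k$, and it is additive: $\lk_{jk}(f_0,f_2)=\lk_{jk}(f_0,f_1)+\lk_{jk}(f_1,f_2)$. If $\phi\in\mathcal M(\Sigma)$, then $f\phi\simeq f$ and $\lk_{jk}(f,f\phi)=0$.
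\end{lemma}
\begin{proof}
Two homotopies glue to a map $\Sigma\times S^1\to X\times S^1$, and the two numbers differ by the intersection of $\Sigma_j\times S^1$ with the torus $\gamma_k\times S^1$. Twice this torus is homologous to a cycle in $K\times S^1$, which bounds because $H_1(X)=0$. As $H_2(X\times S^1)\cong H_2(X)$ is free, the torus is null-homologous.

Two choices of $\gamma_k$ are homologous in $(\Sigma_k,\partial\Sigma_k)$, and the track of a homology shows that they give the same number. Additivity follows by concatenating homotopies.

The complement of all components other than $f(\Sigma_j)$ is simply-connected. By the argument for \eqref{eq:htpy}, the maps $f|_{\Sigma_j}$ and $f\phi|_{\Sigma_j}$ are homotopic there. Moving one component at a time gives a homotopy in which different components have disjoint tracks.
\end{proof}

\subsection{A 5-manifold bounded by the two exteriors}
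For the rest of this section, assume (i) and (ii) of Theorem~\ref{main} and fix a track $T$.

Plane bundles over $\Sigma$ with oriented total space and a framing over $\partial\Sigma$ are classified by their relative Euler numbers. Hence there are a disc bundle $\nu\to\Sigma$ and orientation-preserving tubular neighborhoods $J_0,J_1\colon\nu\to X$ of $f_0,f_1$ that agree over $\partial\Sigma$. We call $(J_0,J_1)$ a \emph{matching}. It identifies the boundaries of the exteriors $E_0$ and $E_1$ with
\[
M:=\overline{\partial X\setminus\nu K}\cup S\nu,
\]
where $S\nu$ is the circle bundle. Note that $M$ may be disconnected. Put $Z:=E_0\cup_M-E_1$.

A matching can be changed along an oriented simple closed curve $c$ in the interior of $\Sigma$. Let $\rho_c$ be the automorphism of $\nu$, supported near $c$, that rotates the fibers through a full turn as one crosses $c$. It is defined for one-sided $c$ too, because a direction across $c$ determines an orientation of the fiber. To \emph{rotate along $c$} is to replace $J_1$ by $J_1\rho_c$.

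Define
\[
V:=(X\times I)\cup(\nu\times I),
\]
where $\nu\times\{i\}$ is attached to $X\times\{i\}$ by $J_i$, and $\nu|_{\partial\Sigma}\times I$ is attached to $\nu K\times I$. This is a compact oriented 5-manifold with boundary $E_0\cup(M\times I)\cup E_1\cong Z$. We write
\[
H:=H_2(Z),\qquad G:=H_2(E_1),\qquad\iota\colon H\to H_2(V),\qquad P:=\iota^{-1}(\operatorname{Tors}H_2(V)).
\]
For $k\in\cN$, let $t_k\in H_2(V)$ be the class of the torus formed by $T(\gamma_k\times I)$ and $\gamma_k\times I\subset\nu\times I$.

\begin{lemma}\label{V}
\begin{enumerate}
\item[(a)] There is a split exact sequence $0\to H_2(X)\to H_2(V)\xrightarrow{p}H_1(\Sigma,\partial\Sigma)\to0$. The $t_k$ form a basis of the torsion subgroup of $H_2(V)$, and $p(t_k)=[\gamma_k]$.
\item[(b)] The map $\lambda$ extends to a homomorphism $H_2(V)\to\Lambda$ that vanishes on $\iota(H)$ and satisfies $\lambda_j(t_k)=\lk_{jk}(f_0,f_1)$ for distinct $j,k\in\cN$.
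\item[(c)] $\iota(H)\cap H_2(X)=\iota(G)$.
\item[(d)] $H$ is free, $G$ is a summand of half its rank, $G^\perp=H_2(E_0)$, and $P$ is a Lagrangian.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Up to homotopy, $V$ is $X\times I$ with $\Sigma\times I$ attached along its boundary. Thus $H_2(V,X\times I)\cong H_1(\Sigma,\partial\Sigma)$, and $T$ defines a retraction $V\to X\times I$. The class $t_k$ is killed by the retraction and maps to $[\gamma_k]$. The claim follows because $H_2(X)$ is free.

(b) The union of $T(\Sigma_j\times I)$ and $\Sigma_j\times I\subset\nu\times I$ is a 3-cycle with $\Lambda_j$ coefficients in the interior of $V$. Define $\lambda_j$ by intersection with this cycle. It has the stated properties by construction.

(c) This follows from (b) and \eqref{eq:lambda}.

(d) By van Kampen's theorem, $\pi_1(Z)$ is free of rank $b_0(M)-1$, so $H$ is free. As $E_0$ and $E_1$ are simply-connected, the sequence of $(Z,E_1)$ becomes
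\[
0\to G\to H\to H_2(E_0,M)\to0.
\]
The last group is the dual of $H_2(E_0)$. So $G$ is a summand and $G=H_2(E_0)^\perp$. By symmetry, $H_2(E_0)$ is a summand and equals $G^\perp$. The two exteriors have the same Euler characteristic and both have $b_3=b_0(M)-1$, so they have the same $b_2$. Finally, the kernel of $H_2(\partial V;\mathbb Q)\to H_2(V;\mathbb Q)$ is a Lagrangian by duality, and $P$ is its intersection with $H$.
\end{proof}

Suppose that $z\in H$ is formed from chains in $E_0$ and $E_1$ with common boundary $y\subset M$. Then, up to a fixed sign, $p\iota(z)$ is the projection to $\Sigma$ of the part of $y$ that lies in $S\nu$.

Call a matching \emph{unlinked} if every $t_k$ lies in $\iota(H)$. Put $\epsilon_k:=\lambda_k(t_k)\in\Z_2$.

\begin{proposition}\label{unlinked}
If \textup{(iii)} holds and $\epsilon_k=0$ for all $k\in\cN$, then the matching is unlinked. Rotating along $c$ adds $c\cdot\gamma_k$ to $\epsilon_k$.
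\end{proposition}
\begin{proof}
Lift $\gamma_k$ to a loop $\tilde\gamma_k\subset S\nu$. It bounds chains in both exteriors, and these form a class $z\in H$ with $p\iota(z)=[\gamma_k]$. Hence $x:=\iota(z)-t_k$ lies in $H_2(X)$, and $\lambda(x)=-\lambda(t_k)$. For $j\notin\cN$ we have $\lambda_j(t_k)=0$ because $t_k$ is torsion. Under the hypotheses the other components of $\lambda(t_k)$ vanish as well. So $x\in\iota(G)$ by \eqref{eq:lambda}, and $t_k\in\iota(H)$.

For any matching, $\epsilon_k=x\cdot f_1(\Sigma_k)$. The class $x$ is represented in $X$ by the homotopy of $\gamma_k$, the two radial annuli from $f_i(\gamma_k)$ to $J_i(\tilde\gamma_k)$, and the two chains in the exteriors. A rotation changes only the annulus and the chain with $i=1$, and that chain misses $f_1(\Sigma_k)$. The old and new annuli together meet $f_1(\Sigma_k)$, mod 2, in the winding number of $\rho_c\tilde\gamma_k$ relative to $\tilde\gamma_k$. This is $c\cdot\gamma_k$.
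\end{proof}

\section{Making the union of the exteriors spin}\label{sec:spin}

The main result of this section is the following.

\begin{theorem}\label{spinunion}
If $f_0$ and $f_1$ satisfy \textup{(i)--(iv)}, then there is an unlinked matching such that $Z$ is spin whenever $E_1$ is spin.
\end{theorem}

\subsection{$\Pin^-$ structures on the characteristic part}
Suppose that the exterior of $f$ is spin. Then $X\setminus f(\Sch)$ is simply-connected and spin, so it has a spin structure $\s_f$, unique up to isomorphism. Let $\gamma$ be a loop in this manifold with a stable trivialization of $TX|_\gamma$, and let $D$ be a 2-chain in $X$ bounded by $\gamma$. The trivialization is compatible with $\s_f$ if and only if
\begin{equation}\label{eq:spin}
w_2(D)+D\cdot f(\Sch)=0\in\Z_2,
\end{equation}
where $w_2(D)$ is the relative Stiefel--Whitney number. Indeed, the left side is independent of $D$, and $D$ can be chosen to miss $f(\Sch)$.

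In particular, $\s_f$ does not extend over the meridian discs of $\Sch$. We recall the descent construction of \cite[Section 6]{KT}. The tangent bundle of the normal circle bundle of $\Sch$ is the pullback of $T\Sch\oplus\det T\Sch$. A spin structure on it is non-bounding on the fibers exactly when it is pulled back from a spin structure on $T\Sch\oplus\det T\Sch$, that is, from a $\Pin^-$ structure on $\Sch$. So $\s_f$ determines a $\Pin^-$ structure $\p_f$, which does not depend on how the normal bundle is parametrized. Its quadratic form $q_f$ satisfies
\[
q_f(x+y)=q_f(x)+q_f(y)+2\,x\cdot y,\qquad q_f(x)\equiv x\cdot x\pmod2.
\]
On orientable components, $q_f$ is twice the Rokhlin form.

\begin{definition}\label{def:omega}
Let $f_0\simeq f_1$ have spin exteriors. By \eqref{eq:htpy} and \eqref{eq:spin}, the structures $\s_{f_0}$ and $\s_{f_1}$ are isomorphic over $\partial X\setminus f_0(\partial\Sch)$. An isomorphism identifies $\p_{f_0}$ with $\p_{f_1}$ over $\partial\Sch$, and these two structures then differ by a class $\tom\in H^1(\Sch,\partial\Sch;\Z_2)$. The isomorphisms form a torsor over $H^0(\partial X;\Z_2)$, so the resulting classes $\tom$ form one coset $\omega(f_0,f_1)\in\Omega$. If the exteriors are not spin, then $\Omega=0$ and we put $\omega=0$.
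\end{definition}

The invariant $\omega$ is additive in the sense of Lemma~\ref{lk}. It vanishes if an orientation-preserving homeomorphism of $X$ fixing $\partial X$ carries $f_0$ to $f_1$. We regard $\tom$ also as an element of $H_1(\Sch;\Z_2)$, with components $\tom_j$ for $j\in\cC$. We will use that every mod 2 homology class on a connected surface is represented by a simple closed curve.

\subsection{The Guillou--Marin congruence}
Let $F$ be a closed surface in a closed oriented topological 4-manifold $Y$. Suppose that $Y\setminus F$ has a spin structure that extends over no meridian disc. The Brown invariant $\beta(F)\in\Z_8$ of the induced $\Pin^-$ structure satisfies
\begin{equation}\label{eq:GM}
2\beta(F)\equiv e(F)-\sigma(Y)+8\operatorname{ks}(Y)\pmod{16}
\end{equation}
by \cite[Theorem 6.3 and Section 9]{KT}. We use the sign convention for quadratic forms under which \eqref{eq:GM} holds as written.

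The isomorphism chosen in Definition~\ref{def:omega} gives such a spin structure for the surface $f_0(\Sch)\cup f_1(\Sch)$ in the double $-X\cup_\partial X$. Let $\beta_j$ be the Brown invariant of $f_0(\Sigma_j)\cup f_1(\Sigma_j)$.

\begin{lemma}\label{brown}
We have $\beta_j=-2q_{f_0}(\tom_j)$ for $j\in\cC$, and
\[
\sum_{j\in\cC}\bigl(e_j(f_1)-e_j(f_0)\bigr)\equiv-4q_{f_0}(\tom)\pmod{16}.
\]
\end{lemma}
\begin{proof}
For $f_1=f_0$ and the identity isomorphism, the $\Pin^-$ structure on the double of $\Sigma_j$ bounds $\Sigma_j\times I$. So its form $q$ has Brown invariant zero. In general the form is $q'(x)=q(x)+2\,x\cdot\tom_j$, where $\tom_j$ lies in the positive half, on which $q=q_{f_0}$. Since $q'(x)=q(x+\tom_j)-q(\tom_j)$, the Gauss sum $\sum_xi^{q'(x)}$ is $i^{-q(\tom_j)}\sum_xi^{q(x)}$. This proves the first formula. The second follows from \eqref{eq:GM}, because the double of $X$ bounds $X\times I$.
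\end{proof}

Taking $f_1=f_0$ shows that $q_{f_0}$ vanishes on the image of $H^0(\partial X;\Z_2)$. This image consists of sums of boundary curves, so $q_{f_0}$ and evaluation on $\gamma_k$ are well defined on $\Omega$.

\subsection{The proof of Theorem~\ref{spinunion}}
Start with any matching. For each $k$ with $\epsilon_k=1$, rotate along a one-sided curve in $\Sigma_k$. By Proposition~\ref{unlinked}, all the $\epsilon_k$ now vanish and the matching is unlinked. If the exteriors are not spin, we are done.

Suppose that they are spin. By (iv) we can choose the isomorphism in Definition~\ref{def:omega} so that $\tom=0$. Then $J_0^*\s_{f_0}$ and $J_1^*\s_{f_1}$ agree rel.\ boundary on the circle bundle over $\Sch$. Over $\Sigma\setminus\Sch$ both are defined on the whole disc bundle, and they differ rel.\ boundary by a class $\eta$. Extend $\eta$ by zero to an element of $H^1(\Sigma,\partial\Sigma;\Z_2)$.

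The two spin structures on $M$ differ by the pullback of $\eta$, and $w_2(Z)$ is the Mayer--Vietoris coboundary of this difference. Therefore
\[
z\cdot z\equiv\eta(p\iota(z))\pmod2\qquad\text{for all }z\in H.
\]
Choose $z_k$ with $\iota(z_k)=t_k$. It lies in the Lagrangian $P$, so $z_k\cdot z_k=0$. Hence $\eta(\gamma_k)=0$ for all $k\in\cN$.

For each $j\notin\cC$, choose a simple closed curve $c_j\subset\Sigma_j$ dual to $\eta|_{\Sigma_j}$, and rotate along it. These curves meet every $\gamma_k$ evenly, so the $\epsilon_k$ remain zero and the matching remains unlinked. A full rotation of a plane generates $\pi_1SO(4)$, so rotating along $c_j$ adds the dual of $c_j$ to $\eta$. Thus $\eta=0$ for the new matching, and $Z$ is spin.\qed

\section{Proof of the main theorem}\label{sec:proof}

\subsection{Strategy of the proof}
A homeomorphism $\Phi$ of $X$ that fixes $\partial X$ has a \emph{variation}
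\[
\Delta_\Phi\colon H_2(X,\partial X)\to H_2(X),\qquad[x]\mapsto[x-\Phi x].
\]
We use the following part of \cite[Theorem A]{OP}, which rests on the pseudo-isotopy theorem of Perron and Quinn; see \cite{GGHKP}.

\begin{theorem}[Orson--Powell]\label{thm:OP}
Suppose that $X$ is not spin, or that $\partial X$ is empty or connected. An orientation-preserving homeomorphism $\Phi$ of $X$ that fixes $\partial X$ and has $\Delta_\Phi=0$ is isotopic to the identity rel.\ boundary.
\end{theorem}

We construct $\Phi$ using three propositions, which are proved in Section~\ref{sec:props}. All three refer to a fixed matching.

\begin{proposition}\label{lagrangian}
Suppose that the matching is unlinked, and that $Z$ is spin if $E_1$ is. Then there is a Lagrangian $L\subset H$ with $H=L\oplus G$ and $\iota(L)\cap H_2(X)=0$.
\end{proposition}

\begin{proposition}\label{extend}
If $L$ is a Lagrangian with $H=L\oplus G$, then the identity of $M$ extends to a homeomorphism $\Psi\colon E_0\to E_1$ such that $[u-\Psi u]\in L$ for every relative $2$-cycle $u$ of $(E_0,M)$.
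\end{proposition}

\begin{proposition}\label{variation}
For such $L$ and $\Psi$, the variation of $\Phi:=\Psi\cup J_1J_0^{-1}$ takes values in $\iota(L)\cap H_2(X)$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{main}]
The conditions are necessary. An isotopy is a homotopy in which different components have disjoint tracks, and its final homeomorphism preserves Euler numbers and spin structures.

Assume (i)--(iv). Suppose first that $X$ is spin and $\partial X$ is disconnected. Choose disjoint locally flat arcs that miss both surfaces and join the components of $\partial X$ in the pattern of a tree. Remove thin tubular neighborhoods of the arcs to obtain $X^\circ$. This manifold is spin and has connected boundary. Both it and the complements of the surfaces in it are simply-connected.

The boundary components of $X$ show that $H_3(X)\to H_3(X,X^\circ)$ is onto, so $H_2(X^\circ)\to H_2(X)$ is an isomorphism. Hence (i) holds in $X^\circ$ by \eqref{eq:htpy}. Condition (ii) is unchanged, (iii) holds by Lemma~\ref{lk}, and (iv) is vacuous. An isotopy of $X^\circ$ extends by the identity to $X$. We may therefore assume that $X$ satisfies the hypothesis of Theorem~\ref{thm:OP}.

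Take the matching given by Theorem~\ref{spinunion}. The three propositions give an orientation-preserving homeomorphism $\Phi$ that fixes $\partial X$ and satisfies $\Phi f_0=f_1$ and $\Delta_\Phi=0$. By Theorem~\ref{thm:OP}, it is isotopic to the identity.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{flexible}]
The pair $(f,f\phi)$ satisfies (i)--(iii), by Lemma~\ref{lk} and because Euler numbers do not depend on the parametrization. If $\phi$ extends, then $\omega(f,f\phi)=0$. If $\omega(f,f\phi)=0$, apply Theorem~\ref{main}.
\end{proof}

We next allow the surface to be reparametrized.

\begin{theorem}\label{unparam}
There is $\phi\in\mathcal M(\Sigma)$ with $f_1\phi$ isotopic to $f_0$ if and only if \textup{(i)--(iii)} hold and $\omega(f_0,f_1)$ has a representative $\tom$ with $q_{f_0}(\tom_j)=0$ for all $j\in\cC$. If $|\cC|\le1$, the last condition follows from \textup{(i)} and \textup{(ii)}.
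\end{theorem}
\begin{proof}
Conditions (i)--(iii) are unaffected by reparametrization, as are the Brown invariants $\beta_j$. If $f_1\phi$ is isotopic to $f_0$, then all the $\beta_j$ vanish for some choice of isomorphism in Definition~\ref{def:omega}. Lemma~\ref{brown} then gives $q_{f_0}(\tom_j)=0$.

Conversely, represent $\tom_j$ by a simple closed curve $c_j\subset\Sigma_j$. It is two-sided because $q_{f_0}(c_j)$ is even. Let $\tau$ be the product of the Dehn twists along the $c_j$. On the double of $\Sigma_j$, with the form $q$ from the proof of Lemma~\ref{brown}, we have
\[
q(\tau x)=q\bigl(x+(x\cdot c_j)c_j\bigr)=q(x)+2\,x\cdot c_j.
\]
The group $H^1(\Sigma_j,\partial\Sigma_j;\Z_2)$ injects into the cohomology of the double. It follows that $\p_{f_0\tau}=\tau^*\p_{f_0}$ differs from $\p_{f_0}$ by $\tom$ rel.\ boundary. So $\omega(f_0\tau,f_1)=0$, and Theorem~\ref{main} shows that $f_0\tau$ is isotopic to $f_1$. Take $\phi=\tau^{-1}$.

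The final statement follows from the congruence in Lemma~\ref{brown}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{connected}]
By the classification of surfaces there is a homeomorphism $F_0\to F_1$ that is the identity on the boundary and, in case (a), preserves orientation. Apply Theorem~\ref{unparam} and \eqref{eq:htpy}. Condition (iii) is vacuous.
\end{proof}

\subsection{Obtaining the homeomorphism}\label{sec:props}
We use an elementary fact about a Lagrangian in a unimodular symmetric form. A basis $\ell_i$ of the Lagrangian extends to a basis $\ell_i,g_i$ of the whole form with
\begin{equation}\label{eq:basis}
\ell_i\cdot g_j=\delta_{ij},\qquad g_i\cdot g_j=0\ \ (i\ne j),\qquad g_i\cdot g_i\in\{0,1\}.
\end{equation}
To obtain the $g_i$, choose duals of the $\ell_i$ and subtract suitable combinations of the $\ell_j$. If the form is even, the $g_i$ span a complementary Lagrangian.

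\begin{proof}[Proof of Proposition~\ref{lagrangian}]
Put $R:=P\cap G$, which is a summand of $H$. The image of $R$ in the free group $H_2(X)$ is torsion, hence zero. Since the form on $G$ is pulled back from $X$, we have $R\perp G$.

\emph{Step 1: $P+G=R^\perp$.} Consider the composite
\[
H\xrightarrow{\ p\iota\ }H_1(\Sigma,\partial\Sigma)\to H_1(\Sigma,\partial\Sigma)/\mathrm{torsion}.
\]
Its kernel contains $P+G$. If $z$ is in the kernel, then $\iota(z)\in H_2(X)+\operatorname{Tors}H_2(V)$ by Lemma~\ref{V}(a). The matching is unlinked, so $\operatorname{Tors}H_2(V)=\iota(P)$. After subtracting an element of $P$, we may assume that $\iota(z)\in H_2(X)$. Lemma~\ref{V}(c) then gives $z\in G+\ker\iota\subset G+P$.

Thus $P+G$ is the kernel of a map to a free group, and is a summand. It lies in $R^\perp$. It also has the same rank as $R^\perp$, because $P$ and $G$ each have half the rank of $H$. So the two are equal.

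\emph{Step 2: a complement of $R$ in $P$.} Let $w\in H/2H$ be the characteristic element, so that $w\cdot z\equiv z\cdot z$. It is orthogonal to the Lagrangian $P$, hence lies in $P/2P$. We claim that there is a splitting $P=R\oplus U$ with $w\in U/2U$.

If $E_1$ is spin, then $w=0$ and any splitting will do. Otherwise $w$ pairs nontrivially with $G$, so $w\notin R/2R$. Choose a splitting $P=R\oplus U_0$ and write $w=r+u$ with $r\in R/2R$ and $0\ne u\in U_0/2U_0$. Let $U$ be the graph of a homomorphism $U_0\to R$ that sends $u$ to $r$ mod 2.

\emph{Step 3: the Lagrangian.} The form on $U^\perp/U$ is unimodular, and it is even by Step 2. Its Lagrangian $P/U$ therefore has a complementary Lagrangian $L/U$. Then $L$ is a Lagrangian of $H$ containing $U$, and $U^\perp=L+P=L+R$. Since $R\oplus U$ is a summand of $H$, we have $H=R^\perp+U^\perp$. By Step 1,
\[
H=P+G+U^\perp=G+L.
\]
Comparing ranks shows that this sum is direct.

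Finally, let $z\in L$ with $\iota(z)\in H_2(X)$. By Lemma~\ref{V}(c), we have $z\in P+G=U+G$. Since $U\subset L$ and $L\cap G=0$, it follows that $z\in U\subset P$. So $\iota(z)$ is a torsion element of $H_2(X)$, and is zero.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{extend}]
Do surgery on a basis of the free group $\pi_1(Z)$. The result $Z'$ is simply-connected. Since the loops also form a basis of $H_1(Z)$, both ends of the trace $W_0$ of the surgery include isomorphically on $H_2$, and this identifies their intersection forms. The Kirby--Siebenmann invariant of $Z'$ vanishes, because $Z'$ is bordant to $Z=\partial V$.

Choose a basis as in \eqref{eq:basis} for $L\subset H$. By Freedman's classification \cite[Theorem 1.5 and Addendum]{Fre}, there is a homeomorphism from $Z'$ to a connected sum of $S^2$-bundles over $S^2$ that takes the $\ell_i$ to the classes of the fibers. Let $W$ be the union of $W_0$ and the boundary connected sum of the associated $D^3$-bundles. Then $W$ is simply-connected, $\partial W=Z$, and $H\to H_2(W)$ is onto with kernel $L$.

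Taking orthogonal complements in $H=L\oplus H_2(E_1)$ gives $H=L\oplus H_2(E_0)$, by Lemma~\ref{V}(d). So both maps $H_2(E_i)\to H_2(W)$ are isomorphisms, and $H_r(W,E_i)=0$ for $r\le2$. The duality $H_r(W,E_i)\cong H^{5-r}(W,E_{1-i})$ shows that the remaining relative groups vanish too. Hence $W$ is a simply-connected $h$-cobordism from $E_0$ to $E_1$ that is a product over $M$.

By the $h$-cobordism theorem \cite[Theorem 7.1A]{FQ}, this product structure extends to $W\cong E_0\times I$. Let $\Psi\colon E_0\to E_1$ be the resulting homeomorphism. The cycle $u-\Psi u$ bounds $u\times I$ in $W$, so its class lies in $L$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{variation}]
After subdivision, a class in $H_2(X,\partial X)$ is represented by $x=u+J_0v$, where $u$ and $v$ are relative cycles of $(E_0,M)$ and $(\nu,\partial\nu)$. Then $\Phi x=\Psi u+J_1v$. The class $\Delta_\Phi[x]$ is represented in $X\times I$ by the cycle made of $x\times\{0\}$, $-\Phi x\times\{1\}$ and $\partial x\times I$.

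In $V$ this cycle is the sum of two cycles. One is made of $u\times\{0\}$, $-\Psi u\times\{1\}$ and $\partial u\times I$, and represents $\iota[u-\Psi u]$. The other is made of $v\times\{0\}$, $-v\times\{1\}$ and $\partial v\times I$, and bounds $v\times I$ in $\nu\times I$. So $\Delta_\Phi[x]=\iota[u-\Psi u]\in\iota(L)$.
\end{proof}

\section{Realizing the invariants}\label{sec:real}

We now prove Theorem~\ref{realize}. Theorem~\ref{main} and additivity show that the invariants relative to $f_0$ determine the isotopy class. To find their possible values, we fix the 1-skeleton of the surface and vary its 2-cells, a reduction also described in \cite[Section 1]{KPRT}.

\subsection{Reduction to discs}
Choose an oriented disc $d_j$ in the interior of each $\Sigma_j$, missing the curves $\gamma_k$. Let $\Sigma'$ be $\Sigma$ with the interiors of these discs removed. Let $J_0\colon\nu\to X$ be a tubular neighborhood of $f_0$, and put
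\[
N:=J_0(\nu|_{\Sigma'}),\qquad X':=\overline{X\setminus N}.
\]
The manifold $X'$ is obtained from $E_0$ by attaching 2-handles, so it is simply-connected.

The group $H_1(\Sigma',\partial\Sigma)$ is free. In it, $\partial d_j=0$ for $j\notin\cN$, and we orient $d_k$ so that $\partial d_k=2\gamma_k$ for $k\in\cN$. Each $\gamma_k$ is primitive in this group, since the torsion of $H_1(\Sigma_k,\partial\Sigma_k)$ is $\Z_2$.

Intersection with curves and arcs in $\Sigma'$ identifies $H_3(X,X')$ with $H^1(\Sigma',\partial\Sigma)$. So the connecting map is a homomorphism
\[
S\colon H^1(\Sigma',\partial\Sigma)\to H_2(X')
\]
onto the kernel of $H_2(X')\to H_2(X)$. Each $S(\alpha)$ is carried by $\partial X'$, so it pairs trivially with $H_2(X')$. We fix the sign of the identification so that $S(\alpha)\cdot f_0(d_k)=\alpha(\partial d_k)$.

Let $\alpha=(\alpha_1,\dots,\alpha_m)$ be a tuple of classes in $H^1(\Sigma',\partial\Sigma)$. An embedding $f$ has \emph{type $\alpha$} if it equals $f_0$ on $\Sigma'$, sends the discs $d_j$ properly into $X'$, and satisfies $[f(d_j)-f_0(d_j)]=S(\alpha_j)$ for all $j$. Such an embedding is homotopic to $f_0$ rel.\ $\Sigma'$.

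\begin{lemma}\label{normal}
Every embedding $f$ homotopic to $f_0$ is isotopic to an embedding of some type $\alpha$.
\end{lemma}
\begin{proof}
The surface $\Sigma'$ is built from a collar of $\partial\Sigma$ using 0- and 1-handles. Smooth $X$ away from a point so that $J_0$ is smooth, and isotope a tubular neighborhood $J$ of $f$ to be smooth near the cores of these handles \cite[Sections 8.1 and 8.2]{FQ}. By general position, a homotopy from $f$ to $f_0$ can be perturbed to an isotopy on the cores. After isotopy extension, $f=f_0$ on the cores and the homotopy is constant there.

Make $J$ and $J_0$ agree over the 0-handles. Over each 1-handle they then differ by an element of $\pi_1SO(3)$. We cancel it by rotating the fibers of $J$, since $\pi_1SO(2)\to\pi_1SO(3)$ is onto. By uniqueness of tubular neighborhoods, a further isotopy fixing the cores gives $J=J_0$ over $\Sigma'$. Now $f(d_j)\subset X'$, and $f\simeq f_0$ rel.\ $\Sigma'$. So each $[f(d_j)-f_0(d_j)]$ vanishes in $H_2(X)$ and lies in the image of $S$.
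\end{proof}

\begin{lemma}\label{formulas}
If $f$ has type $\alpha$, then
\begin{equation}\label{eq:orth}
\alpha_j(\partial d_k)+\alpha_k(\partial d_j)=0\qquad\text{for all }j\ne k.
\end{equation}
Its invariants relative to $f_0$ are
\begin{equation}\label{eq:inv}
a_k=\alpha_k(\gamma_k),\qquad\lk_{jk}\equiv\alpha_j(\gamma_k)\pmod2,\qquad\omega=\Bigl[\,\sum_{j\in\cC}\alpha_j|_{\Sch}\bmod2\Bigr].
\end{equation}
Here $\alpha_j$ mod $2$ extends uniquely over $\Sigma$, because it vanishes on every $\partial d_k$.
\end{lemma}
\begin{proof}
The left side of \eqref{eq:orth} is the intersection number of $f_0(d_j)+S(\alpha_j)$ with $f_0(d_k)+S(\alpha_k)$, and these classes are represented by disjoint discs.

Fix a nowhere zero section of $\nu|_{\Sigma'}$ extending the framing of $K$. Then $e_k$ is the self-intersection of the disc $d_k$ relative to this section. It therefore changes by $2\alpha_k(\partial d_k)=4\alpha_k(\gamma_k)$.

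Take a homotopy from $f_0$ to $f$ rel.\ $\Sigma'$. On $d_j$ it gives a 3-chain $B_j$ in $X$, whose class in $H_3(X,X')$ is $\alpha_j$ modulo the image of $H_3(X)$. That image is the image of $H^0(\partial X)$, so it vanishes on closed curves and in $\Omega$. Hence $\lk_{jk}=B_j\cdot f_0(\gamma_k)=\alpha_j(\gamma_k)$ mod 2.

Finally, consider a loop in $(\partial X\cup N)\setminus f_0(\Sch)$. By \eqref{eq:spin}, the structures $\s_f$ and $\s_{f_0}$ differ on it by its intersection number with $\sum_{j\in\cC}B_j$. Their difference on such loops determines $\tom$ modulo the image of $H^0(\partial X;\Z_2)$. This gives the formula for $\omega$.
\end{proof}

\subsection{The proof of Theorem~\ref{realize}}
Condition \eqref{eq:orth} says that $\alpha_j(\gamma_k)=0$ for $j\notin\cN$, and that $\alpha_j(\gamma_k)=-\alpha_k(\gamma_j)$ for distinct $j,k\in\cN$. Lemmas~\ref{normal} and~\ref{formulas} therefore show that $a_k$ is an integer, that $\lk_{jk}=\lk_{kj}$, and that (R1) holds. Lemma~\ref{brown} gives (R2).

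Conversely, let $(a,l,\omega)$ satisfy (R1) and (R2), and fix a representative $\tom$. We choose $\alpha$ satisfying \eqref{eq:orth} and \eqref{eq:inv}, using that the $\gamma_k$ are primitive. For $j\ne k$, let $\alpha_j$ vanish on $\Sigma_k\cap\Sigma'$ unless $j,k\in\cN$. In that case choose it with $\alpha_j(\gamma_k)=-\alpha_k(\gamma_j)\equiv l_{jk}$. Then choose $\alpha_k$ on $\Sigma_k\cap\Sigma'$ so that $\alpha_k(\gamma_k)=a_k$ if $k\in\cN$, and so that $\sum_{j\in\cC}\alpha_j\equiv\tom$ there if $k\in\cC$. These two requirements are compatible by (R1). It remains to find an embedding of type $\alpha$.

Represent $f_0(d_j)+S(\alpha_j)$ by a generically immersed disc $D_j$ in $X'$ with boundary $f_0(\partial d_j)$. Add cusps to make its self-intersection number zero. The mutual intersection numbers vanish by \eqref{eq:orth}. The meridian discs of $f_0$, capped off in $E_0$, are algebraically dual spheres for the $D_j$.

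The disc $D_j$ has a framed algebraic dual exactly when $j\notin\cC$. Indeed, if $E_0$ is spin, then every dual of $D_j$ has odd square when $j\in\cC$ and even square otherwise. If $E_0$ is not spin, the parity can be corrected by adding a class from $E_0$.

Pair the double points of $D_{\cC}:=\bigcup_{j\in\cC}D_j$ by framed Whitney discs with disjointly embedded boundaries. Let $t\in\Z_2$ count the intersections of their interiors with $D_{\cC}$. We use the following case of \cite[Theorems 1.2 and 1.6]{KPRT}: if $t=0$, then the $D_j$ are homotopic rel.\ boundary to disjoint embedded discs with geometrically dual immersed spheres. The union of these discs with $f_0(\Sigma')$ is an embedding of type $\alpha$. Its complement is simply-connected, because the dual spheres kill all the meridians.

We finish by showing that $t=1$ is impossible. Suppose that $t=1$, and choose $j\in\cC$. The trefoil has Arf invariant one, so it bounds an immersed disc in $D^4$ with zero self-intersection number and with $t=1$ \cite{FK,Mat}. Take the boundary connected sum of this disc with $D_j$. The new collection has $t=0$, so it is homotopic to disjoint embedded discs with geometric duals. Their boundary differs from the original one by a local trefoil.

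Remove this trefoil by the genus one cobordism, in a collar of $\partial X'$, that comes from its Seifert surface. Together with $f_0(\Sigma')$, we obtain an embedding $f^+$ of the surface in which $d_j$ is replaced by a punctured torus. The relative homology classes in $X'$ are still $f_0(d_i)+S(\alpha_i)$. The computations of the Euler numbers and of the $\Pin^-$ structure over $\Sigma'$ in Lemma~\ref{formulas} use only these classes, so they apply to $f^+$. On the extra handle, the Rokhlin form is that of the Seifert surface of the trefoil \cite{FK}, which contributes $4$ to the Brown invariant.

Now glue the characteristic parts of $f_0$ and $f^+$ in the double of $X$. As in Lemma~\ref{brown}, the resulting surface has Brown invariant $-2q_{f_0}(\tom)+4$ and Euler number $4\sum_{k\in\cC\cap\cN}a_k$. So \eqref{eq:GM} gives
\[
4\sum_{k\in\cC\cap\cN}a_k\equiv-4q_{f_0}(\tom)+8\pmod{16},
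\]
which contradicts (R2). Hence $t=0$, and the proof is complete.\qed

\begin{thebibliography}{GGHKP}
\bibitem[Boy86]{Boy86} S. Boyer, \emph{Simply-connected 4-manifolds with a given boundary}, Trans. Amer. Math. Soc. 298 (1986), 331--357.
\bibitem[Boy93]{Boy93} S. Boyer, \emph{Realization of simply-connected 4-manifolds with a given boundary}, Comment. Math. Helv. 68 (1993), 20--47.
\bibitem[CKSS02]{CKSS} J. S. Carter, S. Kamada, M. Saito and S. Satoh, \emph{Bordism of unoriented surfaces in 4-space}, Michigan Math. J. 50 (2002).
\bibitem[COP23]{COP} A. Conway, P. Orson and M. Powell, \emph{Unknotting nonorientable surfaces}, preprint, 2023.
\bibitem[Fre82]{Fre} M. Freedman, \emph{The topology of four-dimensional manifolds}, J. Differential Geom. 17 (1982), 357--453.
\bibitem[FK78]{FK} M. Freedman and R. Kirby, \emph{A geometric proof of Rochlin's theorem}, Proc. Sympos. Pure Math. 32, Part 2 (1978), 85--97.
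\bibitem[FQ90]{FQ} M. Freedman and F. Quinn, \emph{Topology of 4-manifolds}, Princeton University Press, 1990.
\bibitem[GGHKP]{GGHKP} D. Gabai, D. Gay, D. Hartman, V. Krushkal and M. Powell, \emph{Pseudo-isotopies of simply connected 4-manifolds}, arXiv:2311.11196.
\bibitem[Hel26]{Hel} S. Hellsten, \emph{Cobordism and concordance of surfaces in 4-manifolds}, arXiv:2601.22152.
\bibitem[Hir02]{Hir} S. Hirose, \emph{On diffeomorphisms over surfaces trivially embedded in the 4-sphere}, Algebr. Geom. Topol. 2 (2002), 791--824.
\bibitem[KPRT24]{KPRT} D. Kasprowski, M. Powell, A. Ray and P. Teichner, \emph{Embedding surfaces in 4-manifolds}, Geom. Topol. 28 (2024); arXiv:2201.03961.
\bibitem[KT90]{KT} R. Kirby and L. Taylor, \emph{Pin structures on low-dimensional manifolds}, London Math. Soc. Lecture Note Ser. 151 (1990), 177--242.
\bibitem[LW97]{LW} R. Lee and D. Wilczy\'nski, \emph{Representing homology classes by locally flat surfaces of minimum genus}, Amer. J. Math. 119 (1997), 1119--1137.
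\bibitem[LL26]{LL} J. Lehman and T. Lewis, \emph{Flexible algebraic curves and fake vanishing cycles}, arXiv:2611.31551.
\bibitem[Mat78]{Mat} Y. Matsumoto, \emph{Secondary intersectional properties of 4-manifolds and Whitney's trick}, Proc. Sympos. Pure Math. 32, Part 2 (1978), 99--107.
\bibitem[MS26]{MS} M. Miller and R. Stees, \emph{Non-concordant 2-links in simply-connected 4-manifolds}, arXiv:2610.38979.
\bibitem[OP25]{OP} P. Orson and M. Powell, \emph{Mapping class groups of simply connected 4-manifolds with boundary}, J. Differential Geom. (2025); arXiv:2207.05986.
\bibitem[Pen26]{Pen} M. Pencovitch, \emph{Simple slice surfaces}, arXiv:2609.22924.
\bibitem[Pyr26]{Pyr} A. Pyronneau, \emph{Knotted surfaces with simply-connected complements}, arXiv:2607.15165.
\bibitem[Sun15]{Sun} N. Sunukjian, \emph{Surfaces in 4-manifolds: concordance, isotopy, and surgery}, Int. Math. Res. Not. (2015); arXiv:1305.6542.
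\bibitem[Wal64]{Wal} C. T. C. Wall, \emph{On simply-connected 4-manifolds}, J. London Math. Soc. 39 (1964), 141--149.
\end{thebibliography}
\end{document}
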